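\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\R{\mathbb{R}}
\newcommand\Loc{{\mathrm{loc}}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\eps{\varepsilon}

\title[Uniqueness of the log--log singularity]
{Uniqueness of the log--log singularity for the 1D critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55; 35B44; 35B40}

\begin{document}
\begin{abstract}
We prove that the one-dimensional critical nonlinear Schr\"odinger equation has only one log--log singularity, up to its symmetries. Given any two $H^1$ solutions that concentrate one soliton more slowly than the conformal rate, one of them can be rescaled, translated and rotated so that their difference converges at the blow-up time in $H^\sigma$, for every $\sigma<1$. In particular, all log--log blow-up profiles have the same singular part. We also find its pointwise behavior at the blow-up point, in modulus and in phase, with explicit constants.
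\end{abstract}

\maketitle

\section{Introduction}

This paper is about the singularities of the mass critical Schr\"odinger equation on the line,
\begin{equation}\label{nls}
i\partial_t u+\partial_x^2u+|u|^4u=0,\qquad (t,x)\in\R\times\R .
\end{equation}
The equation is locally well-posed in $H^1(\R)$ (see \cite{Caz}), and its flow preserves
\[
M(u)=\int|u|^2,\qquad J(u)=\Im\int(\partial_xu)\bar u,\qquad
E(u)=\frac12\int|\partial_xu|^2-\frac16\int|u|^6 .
\]
The ground state $Q(x)=3^{\frac14}(\cosh 2x)^{-\frac12}$ solves $Q''-Q+Q^5=0$. There is no blow-up when $M(u)<M(Q)$ \cite{We83}. When $M(u)=M(Q)$, the only blow-up solutions are the pseudo-conformal images of $e^{it}Q$ \cite{Me93}. Their gradient grows like $(T-t)^{-1}$, which is called the conformal rate.

An $H^1$ solution $u$ on $[t_0,T)$, with $T<+\infty$, will be called a \emph{one-bubble solution} if there are $r_*\in L^2(\R)$ and parameters $\lambda_*(t)\to0$, $\xi_*(t)$, $\gamma_*(t)$ such that
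\begin{equation}\label{onebubble}
u(t)-\frac{e^{i\gamma_*(t)}}{\lambda_*^{\frac12}(t)}\,Q\Bigl(\frac{\cdot-\xi_*(t)}{\lambda_*(t)}\Bigr)\to r_*\quad\text{in $L^2(\R)$ as $t\uparrow T$.}
\end{equation}
The function $r_*$, which is the weak limit of $u(t)$, is the \emph{blow-up profile}. We say that $u$ is \emph{slow} if, in addition,
\begin{equation}\label{slow}
\liminf_{t\uparrow T}\,(T-t)\|\partial_xu(t)\|_{L^2}=0 .
\end{equation}
Here is what is known about blow-up solutions such that
\begin{equation}\label{mass}
M(Q)<M(u)<M(Q)+\delta_0,\qquad\text{$\delta_0>0$ small.}
\end{equation}
\begin{description}
\item[One bubble \cite{MR04,MR05}] All of them are one-bubble solutions, and $\xi_*(t)$ converges to a blow-up point $x_0$.
\item[Two regimes \cite{Ra,MR06}] The slow ones are exactly those which obey the log--log law
\begin{equation}\label{loglog}
\|\partial_xu(t)\|_{L^2}\sim\|Q'\|_{L^2}\sqrt{\frac{\log|\log(T-t)|}{2\pi(T-t)}} .
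\end{equation}
This law was predicted in \cite{Fr,LPSS}, and the first examples are due to Perelman \cite{Pe}.
\item[Stability \cite{MRa,Ra,MR06}] The initial data of the slow solutions form an open subset of $H^1$, which contains all the data of negative energy satisfying \eqref{mass}.
\item[Profiles of the other solutions \cite{MR05}] If $u$ is not slow, then $r_*\in H^1$ and $r_*(x_0)=0$. Examples with flat profiles were constructed in \cite{BW}, and examples with $r_*(x)=|x|+i\kappa x^2$ near $x_0=0$ in \cite{MN}.
\item[Profiles of slow solutions \cite{MR05}] For $R$ small,
\begin{equation}\label{MRbound}
\frac{C^{-1}}{(\log|\log R|)^2}\le\int_{|x-x_0|<R}|r_*|^2\le\frac{C}{(\log|\log R|)^2}.
\end{equation}
\end{description}
For recent results on the blow-up rate at large mass, we refer to \cite{KK}.

Martel and Naumkin \cite{MN} raise the problem of describing the regularity of all possible blow-up profiles and their behavior at the blow-up point. We consider this problem in the stable regime. The estimates \eqref{loglog} and \eqref{MRbound} are compatible with a large family of different singularities, since they say nothing about the phase and leave room for many corrections to the rate. Our first result shows that there is only one.

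We do not assume \eqref{mass}. We will see that for any slow one-bubble solution, $\xi_*(t)$ has a limit $x_0$.

\begin{theorem}\label{th1}
Let $u$ and $U$ be two slow one-bubble solutions of \eqref{nls}, with profiles $r_*$ and $R_*$. Let $T$ and $x_0$ be the blow-up time and the blow-up point of $u$. There exist $\mu>0$ and $\bar t,\bar x,\bar\gamma\in\R$ such that the solution
\[
\widetilde U(t,x)=\frac{e^{i\bar\gamma}}{\mu^{\frac12}}\,U\Bigl(\frac{t-\bar t}{\mu^2},\frac{x-\bar x}{\mu}\Bigr)
\]
blows up at time $T$ and, for all $\sigma\in[0,1)$ and $\kappa>0$,
\begin{gather}
u(t)-\widetilde U(t)\ \text{ converges in $H^\sigma(\R)$ as $t\uparrow T$},\label{th1a}\\
\lim_{t\uparrow T}\,(T-t)^{\kappa}\|\partial_x(u-\widetilde U)(t)\|_{L^2}=0.\label{th1b}
\end{gather}
Moreover,
\begin{equation}\label{th1c}
r_*=\frac{e^{i\bar\gamma}}{\mu^{\frac12}}R_*\Bigl(\frac{\cdot-\bar x}{\mu}\Bigr)+h_*,\qquad h_*\in\bigcap_{\sigma<1}H^\sigma(\R),\qquad h_*(x_0)=0.
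\end{equation}
\end{theorem}

Our second result identifies the singularity of the profile.

\begin{theorem}\label{th2}
Let $u$ be a slow one-bubble solution of \eqref{nls}. After modifying $r_*$ on a null set, we have, as $x\to0$,
\begin{equation}\label{th2a}
r_*(x_0+x)=(1+o(1))\Biggl(\frac{\sqrt3\,\pi^5}{128\,|x|\,\bigl|\log|x|\bigr|\,\bigl(\log\bigl|\log|x|\bigr|\bigr)^3}\Biggr)^{\frac12}e^{i\Phi(|x|)},
\end{equation}
where $\Phi$ is a real $\mathcal C^1$ function such that $\Phi'(r)\sim-\frac{\log|\log r|}{\pi r}$ as $r\downarrow0$. Moreover, as $t\uparrow T$,
\begin{multline}\label{th2b}
2\pi(T-t)\frac{\|\partial_xu(t)\|_{L^2}^2}{\|Q'\|_{L^2}^2}\\
=\log|\log(T-t)|+4\log\log|\log(T-t)|+\log\frac{256}{\pi^6}+o(1).
\end{multline}
\end{theorem}

\begin{remark}
Under \eqref{mass}, both theorems apply to every log--log solution, and thus to every solution of negative energy. No symmetry, decay or regularity beyond $H^1$ is assumed. The solution $U$ can be fixed once and for all.
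\end{remark}

\begin{remark}
Each of $u$ and $\widetilde U$ blows up in $H^\sigma$ for all $\sigma>0$. By \eqref{th1b}, the ratio of $\|\partial_xu\|_{L^2}$ and $\|\partial_x\widetilde U\|_{L^2}$ is $1+O((T-t)^{\frac12-\kappa})$. Thus two log--log solutions approach each other at a power rate, although by \eqref{th2b} they approach the law \eqref{loglog} extremely slowly.
\end{remark}

\begin{remark}
Since the solutions are only in $H^1$, one cannot expect \eqref{th1a} for $\sigma>1$. We do not reach the endpoint $\sigma=1$, and we do not determine which remainders $h_*$ occur in \eqref{th1c}.
\end{remark}

\begin{remark}
On the way to Theorem~\ref{th2}, we justify the adiabatic law of the physics literature \cite{Fr,LPSS,Ma,Fi} with its exact constant; see \eqref{adiabatic}. The expansion \eqref{th2b} is the one that this law predicts.
\end{remark}

\subsection*{Sketch of the proof}
In rescaled variables $(s,y)$, a slow solution with scale $\lambda$ is close to an almost self-similar profile $\bQ_b$, where $b\approx-\lambda_s/\lambda$ is positive and tends slowly to $0$. The linearized flow around $\bQ_b$ has three kinds of directions. Four directions correspond to the phase, the blow-up time, the blow-up point and the mass of the bubble. They are neutral or unstable. Two directions, related to the energy and the momentum of the bubble, are stable. The remaining directions form the radiation, and the collapse should contract its $\dot H^1$ norm by a factor $\lambda$.

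The first step is to prove this contraction with an almost sharp rate. The usual linearized energy contains the $L^2$ norm, which is not contracted. We subtract from it a second conserved form, built from the sign of the linearized operator. The result is $\|\partial_yh\|_{L^2}^2$ plus a localized term (Lemma~\ref{le:E}). It is coercive because the linearized operator has no resonance, a fact which is also the starting point of \cite{MN}. That the sign of the linearized operator is a localized perturbation of $\sigma_3$ is known from the theory of asymptotic stability; see \cite{BS}.

The second step is to remove the four other directions. Three of them are handled by symmetries. The fourth, the mass of the bubble, is not a symmetry. However, along $U$ the excess mass of the bubble takes every small positive value, so it can be matched by choosing the time at which we look at $U$. We match $u$ and $U$ at a late time, integrate the stable directions forward and the others backward (Proposition~\ref{pr:comp}), and let the matching time tend to $T$. This is in the spirit of the asymptotic phase property of normally hyperbolic manifolds \cite{Fe}. It needs no information on the exponentially small loss of mass.

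For Theorem~\ref{th2}, we apply the same proposition to $u$ and to a self-similar function with an outgoing tail. Such tails go back to \cite{Pe,MR04}, and their mass flux drives the analysis of \cite{MR06}; see also \cite{BMR}. Here the error in the comparison is exponentially smaller than the tail, so that both the flux and the profile can be read off from it.

Apart from the linear facts in Lemma~\ref{le:spec} and classical tools, the proofs are self-contained. In particular, they do not use \eqref{loglog}.

\subsection*{Notation}
Let $f(u)=|u|^4u$, with real differential $f'(u)$. Let $\langle g,h\rangle=\Re\int g\bar h$, $\Lambda=\frac12+y\partial_y$ and $\langle y\rangle=(1+y^2)^{\frac12}$. A prime on a function of $y$ denotes $\partial_y$. We use the space
\[
X=\{h\in H^1_\Loc(\R):h'\in L^2\},\qquad\|h\|_X^2=\|h'\|_{L^2}^2+|h(0)|^2,
\]
in which Schwartz functions are dense, and the norm $\|h\|_\Loc=\|\langle y\rangle^{-2}h\|_{H^1}$. Note that
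\begin{equation}\label{hardy}
|h(y)|\lesssim\langle y\rangle^{\frac12}\|h\|_X,\qquad\|h\|_\Loc\lesssim\|h\|_X .
\end{equation}
Implicit constants may depend on the solutions and on fixed exponents, but never on time.

\section{Linearization around the soliton}

\subsection{Linearized operator}
Let $L_+=-\partial_y^2+1-5Q^4$ and
\[
\cL h=-h''+h-f'(Q)h,\qquad f'(Q)h=3Q^4h+2Q^4\bar h,\qquad A=-i\cL .
\]
Let $\rho$ be the even $H^1$ solution of $L_+\rho=\frac14y^2Q$. It satisfies $\langle\rho,Q\rangle=\frac18\int y^2Q^2$. Set
\begin{align*}
X_0&=\operatorname{span}_\R\{iQ,\ \Lambda Q,\ Q',\ \rho,\ iy^2Q,\ iyQ\},\\
X_c&=\{h\in X:\langle h,ig\rangle=0\text{ for all }g\in X_0\}.
\end{align*}
Then $X=X_0\oplus X_c$. The projection $\Pi$ onto $X_0$ is given by scalar products with Schwartz functions and commutes with $A$ \cite{We85}. With $\vec h=(h,\bar h)$, the equation $\partial_sh=Ah$ reads $i\partial_s\vec h=\cH\vec h$, where
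\[
\cH=\cH_0+\cV,\quad\cH_0=\sigma_3(1-\partial_y^2),\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\cV=Q^4\begin{pmatrix}-3&-2\\2&3\end{pmatrix}.
\]
The operator $\sigma_3\cH$ is self-adjoint. We use the following known facts. Part (i) is in \cite{We85}, and parts (ii) and (iii) are in \cite[Section~2]{KS}, following \cite{Pe}.

\begin{lemma}\label{le:spec}
\begin{enumerate}[{\rm(i)}]
\item For $h\in H^1\cap X_c$, $\langle\cL h,h\rangle\gtrsim\|h\|_{H^1}^2$.
\item The spectrum of $\cH$ is $\{0\}\cup(-\infty,-1]\cup[1,+\infty)$. The only eigenvalue is $0$, with generalized kernel spanned by $\{\vec g:g\in X_0\}$. The equations $\cH\vec g=\pm\vec g$ have no nonzero bounded solution.
\item For $h\in X_c\cap L^1\cap L^2$, $\|e^{sA}h\|_{L^\infty}\lesssim|s|^{-\frac12}\|h\|_{L^1}$.
\end{enumerate}
\end{lemma}

Since $\|(e^{is\partial_y^2}-1)h\|_{L^\infty}\lesssim|s|^{\frac14}\|h'\|_{L^2}$ and $f'(Q)$ is bounded on $X$, the group $e^{sA}$ is strongly continuous on $X$. It preserves $X_c$.

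\subsection{A conserved form of homogeneous type}

\begin{lemma}\label{le:E}
There is a symmetric real-linear operator $\cW$ such that, for all $m\geq0$,
\begin{equation}\label{Wloc}
\|\langle y\rangle^m\cW h\|_{L^2}\lesssim\|\langle y\rangle^{-2}h\|_{L^2},\qquad
\|\langle y\rangle^m\cW h\|_{H^1}\lesssim\|h\|_\Loc,
\end{equation}
and such that the quadratic form $\cE(h)=\|h'\|_{L^2}^2+\langle\cW h,h\rangle$ has the following properties.
\begin{enumerate}[{\rm(i)}]
\item It is preserved by $e^{sA}$, and for all $h\in X$,
\begin{equation}\label{consid}
\langle h',(if'(Q)h)'\rangle+\langle\cW h,Ah\rangle=0 .
\end{equation}
\item For $h\in X_c$, $\|h\|_X^2\lesssim\cE(h)\lesssim\|h\|_X^2$.
\end{enumerate}
Moreover, for $h\in X_c$, $e^{sA}h\rightharpoonup0$ in $X$ as $|s|\to+\infty$.
\end{lemma}

\begin{proof}
For $z=\frac12+i\tau$, $\tau\in\R$, let $R=(\cH-z)^{-1}$ and $R_0=(\cH_0-z)^{-1}$. By Lemma~\ref{le:spec}~(ii), $R$ is bounded on $L^2$, uniformly in $\tau$. On any polynomially weighted $L^2$ space, the explicit kernel of $R_0$ gives $\|R_0\|\lesssim\langle\tau\rangle^{-1}$ and $\|\partial_yR_0\|\lesssim\langle\tau\rangle^{-\frac12}$. Therefore, the operator
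\[
\mathcal K=\frac1\pi\int_\R(R-R_0)\,d\tau=-\frac1\pi\int_\R R_0(\cV-\cV R\cV)R_0\,d\tau
\]
and its adjoint map $\langle y\rangle^mL^2$ to $\langle y\rangle^{-m}H^1$, for all $m$. As $n\to+\infty$, $\frac1\pi\int_{-n}^nR_0\,d\tau$ converges strongly to $\operatorname{sign}(\cH_0-\frac12)=\sigma_3$. Hence $\sigma_3+\mathcal K$ is the strong limit of $\frac1\pi\int_{-n}^nR\,d\tau$, and it commutes with $e^{-is\cH}$. This group preserves the Hermitian form $(\sigma_3\cdot,\cdot)_{L^2}$, so that
\[
q(h)=\tfrac12\Re\bigl(\sigma_3(\sigma_3+\mathcal K)\vec h,\vec h\bigr)_{L^2}=\|h\|_{L^2}^2+\tfrac12\Re(\sigma_3\mathcal K\vec h,\vec h)_{L^2}
\]
is preserved by $e^{sA}$. So is $\cE(h)=\langle\cL h,h\rangle-q(h)$, in which the $L^2$ norms cancel. This defines $\cW$ and proves \eqref{Wloc} and (i) for Schwartz functions. Both assertions of (i) extend to $X$ by density.

By \eqref{hardy} and \eqref{Wloc}, the form $\langle\cW h,h\rangle$ is compact on $X$. Let $h\in X_c$ be a Schwartz function. By Lemma~\ref{le:spec}, $e^{sA}h$ is bounded in $H^1$ and tends to $0$ in $L^\infty$, hence weakly in $X$. Thus $\cE(h)=\lim\|(e^{sA}h)'\|_{L^2}^2\ge0$, and $\cE\geq0$ on $X_c$ by density.

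The form $\cE$ is a compact perturbation of $\|\cdot\|_X^2$. If (ii) fails, its null space in $X_c$ is therefore nontrivial, finite-dimensional, and invariant by $e^{sA}$. Its complexification then contains a nonzero solution $\vec g\in X^2$ of $\cH\vec g=z\vec g$. Each component of $\vec g$ solves a constant coefficient equation with an exponentially decaying right-hand side. Since $\vec g\,'\in L^2$, either $\vec g\in L^2$, or $z=\pm1$ and $\vec g$ is bounded. By Lemma~\ref{le:spec}~(ii), $\vec g$ belongs to the complexification of $X_0$, a contradiction. This proves (ii). The group is now bounded on $X_c$, and the last assertion follows by density.
\end{proof}

\section{Approximate blow-up solutions in rescaled variables}

\subsection{Rescaled variables}
Given $\mathcal C^1$ functions $\lambda>0$, $\xi$ and $\gamma$, set
\begin{equation}\label{cov}
u(t,x)=\lambda^{-\frac12}e^{i\gamma}v(s,y),\qquad y=\frac{x-\xi}\lambda,\qquad ds=\frac{dt}{\lambda^2}.
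\end{equation}
Then \eqref{nls} becomes
\begin{equation}\label{eqv}
\partial_sv=i\bigl(v''-v+f(v)\bigr)+\cD v,\qquad
\cD=\frac{\lambda_s}\lambda\Lambda+\frac{\xi_s}\lambda\partial_y-i(\gamma_s-1).
\end{equation}

\subsection{Localized profiles}
Inverting $L_+$ on even functions, we find real, even, exponentially decaying Schwartz functions $\rho_1=\rho,\rho_2,\dots,\rho_6$ such that $P_a=Q+\sum_ja^j\rho_j$ satisfies
\begin{equation}\label{eqP}
P_a''-P_a+P_a^5+\tfrac a4y^2P_a=O(a^7).
\end{equation}
The error is a polynomial in $a$ with Schwartz coefficients. For small $p=(a,b,\beta)\in\R^3$, let
\[
Q_p=e^{i(\beta y-b\frac{y^2}4)}P_a,\qquad\bQ_b=Q_{(b^2,b,0)}.
\]
A direct computation gives
\begin{multline}\label{eqQ}
i\bigl(Q_p''-Q_p+f(Q_p)\bigr)\\
=b\Lambda Q_p-2\beta Q_p'+i\beta^2Q_p+(a-b^2)\partial_bQ_p-b\beta\,\partial_\beta Q_p+O(a^7).
\end{multline}
Multiplying \eqref{eqP} by $\Lambda P_a$, we also find
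\begin{equation}\label{EQ}
E(Q_p)=\frac{b^2-a}8\int y^2P_a^2+\frac{\beta^2}2\int P_a^2+O(a^7).
\end{equation}
Last, $J(Q_p)=\beta\int P_a^2$ and
\begin{equation}\label{MQ}
M(Q_p)=M(Q)+m_0a+O(a^2),\qquad m_0=\frac14\int y^2Q^2=\frac{\sqrt3\,\pi^3}{128}.
\end{equation}

\subsection{Profiles with an outgoing tail}
The next lemma is needed only for Theorem~\ref{th2}. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{le:V}
For $b>0$ small, there is a smooth even function $V_b$, which depends continuously on $b$ locally uniformly in $y$, with the following properties.
\begin{enumerate}[{\rm(i)}]
\item $\|V_b-\bQ_b\|_X\lesssim b^{12}$, $|V_b(y)|\lesssim\langle y\rangle^{-\frac12}$ and $\|V_b'\|_{L^1}\lesssim1$.
\item The function $\Psi_b=V_b''-V_b+ib\Lambda V_b+f(V_b)$ equals $f(V_b)$ for $|y|\geq b^{-1}$, and
$\|\Psi_b\|_{H^1}+\|\Psi_b\|_{W^{1,1}}\lesssim e^{-3.1/b}$.
\item There is $z_b\in\mathbb C$ with $|z_b|^2\sim4\sqrt3\,b^{-1}e^{-\pi/b}$ as $b\to0$ such that, for $|y|\geq b^{-2}$,
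\[
V_b(y)=z_b|y|^{-\frac12-\frac ib}\bigl(1+O(b^{-3}y^{-2})\bigr),\qquad|V_b'(y)|\lesssim b^{-1}|z_b||y|^{-\frac32}.
\]
\end{enumerate}
\end{lemma}

\section{Modulation around the approximate blow-up solution}

\subsection{Decomposition by modulation}
The derivatives of $\lambda^{-\frac12}e^{i\gamma}Q_p(\frac{\cdot-\xi}\lambda)$ with respect to its six parameters, taken at $Q$, form a basis of $X_0$. By the implicit function theorem, any $g$ close to $Q$ in $X$ can thus be written in a unique way as
\begin{equation}\label{dec}
g=\lambda^{-\frac12}e^{i\gamma}(Q_p+\eps)\Bigl(\frac{\cdot-\xi}\lambda\Bigr),\qquad\eps\in X_c,
\end{equation}
with $(\lambda,\xi,\gamma,p)$ close to $(1,0,0,0)$. The parameters depend on $g$ only through scalar products with Schwartz functions. For $p_0$ small,
\begin{equation}\label{declip}
|\lambda-1|+|\xi|+|\gamma|+|p-p_0|+\|\eps\|_X\lesssim\|g-Q_{p_0}\|_X .
\end{equation}

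Let $u$ be a one-bubble solution, and write it as $Q+e$ in the variables given by $(\lambda_*,\xi_*,\gamma_*)$. By \eqref{onebubble}, $e$ is bounded in $L^2$ and tends to $0$ in $L^2_\Loc$. Approximating $r_*$ by $H^1$ functions and using the Gagliardo--Nirenberg inequality, we get, for any $\kappa>0$ and $t$ close to $T$,
\begin{equation}\label{L6}
\|e\|_{L^6}^6\le\kappa\|e'\|_{L^2}^2+C_\kappa\lambda_*^2 .
\end{equation}
Since
\[
\lambda_*^2E(u)=E(Q+e)=\tfrac12\|e'\|_{L^2}^2-\langle Q,e\rangle+O\Bigl(\int Q^4|e|^2+|e|^6\Bigr),
\]
we deduce that $\|e\|_X\to0$. Hence, for $t$ close to $T$, there are $\mathcal C^1$ parameters $(\lambda,\xi,\gamma,p)$ such that, in the variables \eqref{cov},
\[
v=Q_p+\eps,\qquad\eps\in X_c,\qquad\|\eps\|_{L^2}\lesssim1,\qquad\lambda+|p|+\|\eps\|_X\to0.
\]
Moreover, $\lambda\|\partial_xu\|_{L^2}\to\|Q'\|_{L^2}$, and \eqref{L6} holds with $(\eps,\lambda)$ in place of $(e,\lambda_*)$, for the same reason.

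\subsection{Modulation equations}
Set
\[
N=\cE(\eps)^{\frac12},\qquad\omega=|b|+N+\lambda,
\]
and
\[
\vec m=\Bigl(\frac{\lambda_s}\lambda+b,\ \frac{\xi_s}\lambda-2\beta,\ \gamma_s-1-\beta^2,\ a_s,\ b_s+b^2-a,\ \beta_s+b\beta\Bigr).
\]

\begin{lemma}\label{le:mod}
Let $\mathcal R=\lambda^2+\omega\|\eps\|_\Loc+\omega^{14}$. For $t$ close to $T$, and some $c,C>0$,
\begin{gather}
|\beta|\lesssim N+\lambda,\qquad cN^2-C\mathcal R\le a-b^2\le C(N^2+\mathcal R),\label{mod1}\\
|\vec m|\lesssim\omega\|\eps\|_\Loc+\omega^{14},\label{mod2}\\
\partial_s\eps=A\eps+\cD\eps+F,\qquad\|F\|_X\lesssim\omega\bigl(\|\eps\|_\Loc+N^2+\omega^{13}\bigr).\label{mod3}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $\beta$ follows from $\lambda J(u)=J(v)=\beta\int P_a^2+O(N)$. Since $E'(Q)=-Q$ and $\langle\eps,Q\rangle=0$, we have
\[
\lambda^2E(u)=E(Q_p)+\tfrac12N^2+O\bigl(|p|\|\eps\|_\Loc+\|\eps\|_\Loc^2+\|\eps\|_{L^6}^6\bigr).
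\]
Using \eqref{EQ} and \eqref{L6}, we obtain first $|a|\lesssim\omega^2$, hence $|p|\lesssim\omega$, and then \eqref{mod1}.

By \eqref{eqv} and \eqref{eqQ}, $\eps$ satisfies the equation in \eqref{mod3} with
\begin{gather*}
F=\vec m\cdot\bigl(\Lambda Q_p,\,Q_p',\,-iQ_p,\,-\partial_aQ_p,\,-\partial_bQ_p,\,-\partial_\beta Q_p\bigr)+iG+O(a^7),\\
G=f(Q_p+\eps)-f(Q_p)-f'(Q)\eps .
\end{gather*}
By \eqref{hardy} and $\|\eps\|_{L^\infty}^4\lesssim N^2$, we have $\|G\|_X\lesssim\omega\|\eps\|_\Loc+N^3$ and $\|\Pi(iG)\|_X\lesssim\omega\|\eps\|_\Loc$. Apply $\Pi$ to the equation. Since $\Pi(\partial_s\eps-A\eps)=0$ and $\|\Pi\cD\eps\|_X\lesssim(\omega+|\vec m|)\|\eps\|_\Loc$, this gives \eqref{mod2}, and then the bound on $F$.
\end{proof}

In particular, $|\lambda_s/\lambda|\lesssim\omega$. As $\lambda\to0$, it follows that $s\to+\infty$ when $t\uparrow T$.

\section{Energy estimates}

In this section, $\cD$ is any operator of the form \eqref{eqv}, and $|\cD|$ is the sum of the absolute values of its three coefficients. We consider a solution $h\in\mathcal C(I,X_c)$, $I=[s_1,s_2]$, of
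\begin{equation}\label{eqh}
\partial_sh=Ah+\cD h+F,\qquad F\in L^\infty(I,X),
\end{equation}
and we set $N_h=\cE(h)^{\frac12}$. In the variables $(t,x)$, the derivative of $h$ solves the free Schr\"odinger equation with a source in $L^1_tL^2_x$. This justifies the identity
\[
\frac d{ds}\|h'\|_{L^2}^2=2\frac{\lambda_s}\lambda\|h'\|_{L^2}^2+2\langle h',(if'(Q)h+F)'\rangle .
\]
We add the derivative of $\langle\cW h,h\rangle$, and we use \eqref{consid} and $|\langle\cW h,\cD h\rangle|\lesssim|\cD|\|h\|_\Loc^2$. We obtain
\begin{equation}\label{dN}
\Bigl|\frac{dN_h}{ds}-\frac{\lambda_s}\lambda N_h\Bigr|\lesssim|\cD|\,\|h\|_\Loc+\|F\|_X .
\end{equation}
The next proposition shows that the local norm is negligible on average.

\begin{proposition}\label{pr:en}
Let $C_1\ge1$ and $\kappa>0$. For $\delta>0$ small enough, the following holds. Assume that, for some constant $\varphi\geq0$,
\[
|I|\le C_1\delta^{-1},\qquad|\cD|\le C_1\delta,\qquad\|F\|_X\le C_1\delta(\|h\|_\Loc+\varphi).
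\]
Then, for $s\in I$,
\begin{gather}
\delta\int_I\|h\|_\Loc\le\kappa\bigl(N_h(s_1)+\varphi\bigr),\label{en1}\\
\Bigl|N_h(s)-\frac{\lambda(s)}{\lambda(s_1)}N_h(s_1)\Bigr|\le\kappa N_h(s_1)+C\varphi,\label{en2}
\end{gather}
where $C$ depends only on $C_1$.
\end{proposition}

\begin{proof}
We start with a compactness property. Let $h_n$ be solutions of equations \eqref{eqh} on a fixed interval $[0,L]$, bounded in $L^\infty X$. Assume that $|\cD_n|+\|F_n\|_X\to0$ uniformly and that $h_n(0)\rightharpoonup h_0$. We claim that
\begin{equation}\label{compact}
\int_0^L\|h_n(s)-e^{sA}h_0\|_\Loc^2\,ds\to0 .
\end{equation}
Indeed, in the variables $(t,x)$, the local smoothing effect of the free equation bounds $\partial_xh_n$ in $L^2_tH^{1/2}_\Loc$. By the Aubin--Lions lemma, $(h_n)$ is relatively compact in $L^2_sH^1_\Loc$. By \eqref{hardy}, large values of $|y|$ contribute uniformly little to $\|\cdot\|_\Loc$. Any limit solves $\partial_sh=Ah$ with data $h_0$, and \eqref{compact} follows.

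In particular, the form $h\mapsto\int_0^1\|e^{sA}h\|_\Loc^2\,ds$ is compact on $X_c$. By Lemma~\ref{le:E}, $e^{sA}$ is a group of isometries of the Hilbert space $(X_c,\cE)$ which tends weakly to $0$. The RAGE theorem \cite[Theorem XI.115]{RS} gives
\[
\lim_{L\to+\infty}\ \sup_{h_0\in X_c,\ \|h_0\|_X\le1}\ \frac1L\int_0^L\|e^{sA}h_0\|_\Loc^2\,ds=0 .
\]

Now let $m=\sup_I\|h\|_X+\varphi$. By \eqref{dN} and Gronwall's lemma, $m\lesssim N_h(s_1)+\varphi$. Also, $\|F\|_X\lesssim\delta m$. Given $\kappa'>0$, we fix $L$ large using the above limit. By \eqref{compact} and a contradiction argument, if $\delta$ is small, then $\int\|h\|_\Loc\le\kappa'Lm$ on every subinterval of $I$ of length $L$. Hence $\int_I\|h\|_\Loc\le(\kappa'|I|+CL)m$. This proves \eqref{en1}, and \eqref{en2} follows by integrating \eqref{dN}.
\end{proof}

\section{Proof of the uniform estimates}

From now on, $u$ is a slow one-bubble solution.

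\subsection{Estimates of the parameters and of the error term}

\begin{proposition}\label{pr:regime}
For $s$ large, $b>0$. Moreover, $N+\lambda=o(b^{12})$ as $s\to+\infty$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:mod} and \eqref{dN},
\begin{equation}\label{crude}
|N_s|+|\lambda_s|+|b_s|\lesssim\omega(N+\lambda)+\omega^{14},\qquad|\omega_s|\lesssim\omega^2 .
\end{equation}

\emph{Step 1.} By \eqref{slow}, $\lambda/(T-t)$ is unbounded, and so $-\lambda_t\to+\infty$ along a sequence of times $s_n\to+\infty$. Since $-\lambda\lambda_t=b+O(\omega^2)$, we have $\lambda/\omega\to0$ and $\liminf b/\omega\geq0$ along this sequence. Let $\omega_n=\omega(s_n)$ and consider the functions
\[
\tau\mapsto\omega_n^{-1}(b,N,\lambda)(s_n+\omega_n^{-1}\tau).
\]
By \eqref{crude}, a subsequence converges locally uniformly to a limit $(\hat b,\hat N,0)$, for $\tau\geq0$ and as long as this limit remains bounded. We have $\hat b(0)\geq0$ and $\hat b(0)+\hat N(0)=1$. Apply Proposition~\ref{pr:en} to \eqref{mod3}, with $\delta=\omega_n$ and $\varphi=O(\omega_n^2)$. By \eqref{en1}, the terms $\omega\|\eps\|_\Loc$ in \eqref{mod1}, \eqref{mod2} and \eqref{dN} disappear in the limit. Thus
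\[
\hat N_\tau=-\hat b\hat N,\qquad c\hat N^2\le\hat b_\tau\le C\hat N^2 .
\]
It follows that the limit is global, that $\hat b$ is nondecreasing and positive for $\tau>0$, and that $\hat N\to0$. Therefore, for any $\kappa>0$, there are arbitrarily large times at which
\begin{equation}\label{cone}
b>0,\qquad N+\lambda\le\kappa b .
\end{equation}

\emph{Step 2.} Let $s_1$ be such a time, with $\kappa$ small and $s_1$ large. Set $b_1=b(s_1)$, $Z_1=(N+\lambda)(s_1)$ and $s_2=s_1+c_0/b_1$. The constant $c_0>0$ is chosen so that \eqref{crude} gives $\omega\le4b_1$ on $[s_1,s_2]$. On this interval, \eqref{crude} yields
\[
N+\lambda\lesssim Z_1+b_1^{13},\qquad b=b_1(1+O(\kappa)).
\]
Thus $\lambda(s_2)/\lambda(s_1)=e^{-c_0+O(\kappa)}$. By \eqref{en2}, with $\delta=b_1$ and $\varphi\lesssim b_1Z_1+b_1^{13}$,
\[
(N+\lambda)(s_2)\le e^{-\frac{c_0}2}Z_1+Cb_1^{13}.
\]
Hence \eqref{cone} holds at $s_2$, and
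\[
\frac{N+\lambda}{b^{12}}(s_2)\le e^{-\frac{c_0}4}\,\frac{N+\lambda}{b^{12}}(s_1)+Cb_1 .
\]
We iterate this step and use $b\to0$ to conclude.
\end{proof}

By Proposition~\ref{pr:regime} and Lemma~\ref{le:mod}, for $s$ large, $\lambda\le b^{12}$ and
\begin{equation}\label{regime}
\|\eps\|_X+|a-b^2|+|\beta|+\Bigl|\frac{\lambda_s}\lambda+b\Bigr|+\Bigl|\frac{\xi_s}\lambda\Bigr|+|\gamma_s-1|+|b_s|\lesssim b^{12}.
\end{equation}
In particular, $\lambda$ is decreasing and, for $s'\le s$ large,
\begin{equation}\label{slowb}
\Bigl|\frac1{b(s)}-\frac1{b(s')}\Bigr|\le\frac1{100}\log\frac{\lambda(s')}{\lambda(s)} .
\end{equation}
Thus $b^{-1}\lesssim|\log\lambda|$. For fixed $k\in\R$ and $\theta>0$, differentiating $b^k\lambda^\theta$ gives
\begin{equation}\label{integ}
\int_s^{+\infty}b^{k+1}\lambda^\theta\,ds'=\bigl(\theta^{-1}+O(b^{10})\bigr)b^k\lambda^\theta .
\end{equation}
It follows that $\xi$, and hence $\xi_*$, has a limit $x_0$, and that
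\begin{equation}\label{Tt}
T-t=\frac{\lambda^2}{2b}\bigl(1+O(b^{10})\bigr),\qquad|\xi-x_0|\lesssim b^{11}\lambda .
\end{equation}

\subsection{Spatial decay}
Let $G$ vanish at infinity, with $G'\in L^1$. Integrating by parts in the kernel of $e^{i\tau\partial_x^2}$ on the set $|x'-x|>R$, we find, for $\tau,R>0$,
\begin{equation}\label{K}
|e^{i\tau\partial_x^2}G(x)|\lesssim\tau^{-\frac12}\int_{|x'-x|\le R}|G(x')|\,dx'+\frac{\tau^{\frac12}}R\|G'\|_{L^1}.
\end{equation}

\begin{lemma}\label{le:decay}
For $s$ large and $y\in\R$, $|v(s,y)|\lesssim\langle y\rangle^{-\frac13}+\lambda^{\frac13}$.
\end{lemma}

\begin{proof}
Fix $s_0$ large and let $D=D(s,y)=\min(\langle y\rangle,\lambda(s_0)/\lambda(s))$. We have $\|\eps\|_{L^\infty}\lesssim b^6$. Thus there is $C_0\geq1$, independent of $s_0$, such that $D^{\frac13}|v|\le C_0$ wherever $D\le b^{-6}$. By continuity, it suffices to assume that $D^{\frac13}|v|\le2C_0$ on $[s_0,s]\times\R$, and to prove that $D^{\frac13}|v(s,y)|\le1$ when $D\geq b^{-6}$.

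By scaling and translation, assume that $\lambda(s)=1$ and $\xi(s)=0$. Define $s_1\in[s_0,s]$ by $\lambda(s_1)=D^{\frac34}$. By \eqref{slowb},
\[
\ell=s-s_1\lesssim(b^{-1}+\log D)\log D\lesssim D^{\frac16}\log D .
\]
For $s'\in[s_1,s]$, write $\lambda'=\lambda(s')$ and $\tau=t(s)-t(s')$, so that $\tau\le\ell\lambda'^2$. If $|x'-y|\le D/2$, then $|x'-\xi(s')|\geq D/4$, and our assumption gives $|u(t(s'),x')|\lesssim\lambda'^{-\frac16}D^{-\frac13}$. By the conservation of mass,
\[
\int_{|x'-y|\le D/2}|f(u)|\lesssim\lambda'^{-\frac12}D^{-1},\qquad\text{while}\qquad\|\partial_xf(u)\|_{L^1}\lesssim\lambda'^{-\frac52}.
\]
The free evolution of $u(t(s_1))$ is $O(\lambda(s_1)^{-\frac12})$ in $L^\infty$, by the Gagliardo--Nirenberg inequality. Duhamel's formula, \eqref{K} and $\lambda'\geq(\tau/\ell)^{\frac12}$ now give
\[
|v(s,y)|\lesssim D^{-\frac38}+\frac{\ell^{\frac54}}D\int_0^{\ell D^{3/2}}\tau^{-\frac34}\,d\tau\lesssim D^{-\frac38}(\log D)^{\frac32}.
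\]
This is at most $D^{-\frac13}$ if $s_0$ is large.
\end{proof}

\subsection{Comparison with a second solution}
Let $\tilde u\in\mathcal C([t(s_1),t(s_2)],X)$ be of the form \eqref{dec}, with continuous parameters $(\tilde\lambda,\tilde\xi,\tilde\gamma,\tilde p)$ and remainder $\tilde\eps\in X_c$. We regard these as functions of the rescaled time $s$ of $u$. Define $\widetilde\Psi$, $w$ and $\Delta$ by
\begin{gather*}
i\partial_t\tilde u+\partial_x^2\tilde u+f(\tilde u)=\tilde\lambda^{-\frac52}e^{i\tilde\gamma}\widetilde\Psi\Bigl(\frac{x-\tilde\xi}{\tilde\lambda}\Bigr),\qquad
\tilde u-u=\lambda^{-\frac12}e^{i\gamma}w(s,y),\\
\Delta=|\tilde\gamma-\gamma|+\Bigl|\log\frac{\tilde\lambda}\lambda\Bigr|+\frac{|\tilde\xi-\xi|}\lambda+|\tilde b-b| .
\end{gather*}

\begin{proposition}\label{pr:comp}
Let $\alpha\in(0,1)$ and $C_1\geq1$. There is $\bar s$ with the following property. Let $\bar s\le s_1\le s_2$, and assume that on $[s_1,s_2]$:
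\begin{enumerate}[{\rm(a)}]
\item $\tilde b>0$ and $\|\tilde\eps\|_X+|\tilde a-\tilde b^2|+|\tilde\beta|\le C_1\tilde b^{12}$;
\item $|Q_{\tilde p}+\tilde\eps|\le C_1(\langle y\rangle^{-\frac13}+(\nu\tilde\lambda)^{\frac13})$, for a constant $\nu\geq0$ such that $\nu\tilde\lambda\le\tilde b^{12}$;
\item $\|\widetilde\Psi\|_X\le(\min_{[s_1,s_2]}b)^{14}\,(\lambda(s_2)/\lambda(s_1))^\alpha$;
\item at time $s_2$, $(\tilde\lambda,\tilde\xi,\tilde\gamma,\tilde a)=(\lambda,\xi,\gamma,a)$ and $|\tilde b-b|\le C_1b^{11}$.
\end{enumerate}
Then, for $s\in[s_1,s_2]$,
\begin{equation}\label{comp}
\Delta(s)\le b(s)^6,\qquad\|w(s)\|_X\lesssim\frac{b(s_1)^{12}}{b(s)^3}\Bigl(\frac{\lambda(s)}{\lambda(s_1)}\Bigr)^\alpha,
\end{equation}
with a constant independent of $s_1$, $s_2$ and $\tilde u$.
\end{proposition}

\begin{proof}
The assumptions persist when $s_1$ is increased, and $\Delta(s_2)\lesssim b^{11}$. By a continuity argument backward in time, it suffices to assume that $\Delta\le b^6$ on $[s_1,s_2]$, and to prove the bound on $w$ together with $\Delta(s_1)\le\frac12b(s_1)^6$. Let $b_1=b(s_1)$ and $W(s)=(\lambda(s)/\lambda(s_1))^\alpha$.

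\emph{Step 1. Decomposition of $w$.} Let $e_\gamma,e_\lambda,e_\xi,e_a,e_b,e_\beta$ be the functions
\[
iQ_p,\quad-\Lambda Q_p,\quad-Q_p',\quad\partial_aQ_p,\quad\partial_bQ_p,\quad\partial_\beta Q_p,\qquad\text{taken at }p=(b^2,b,0).
\]
They are $O(b)$ perturbations of a basis of $X_0$. We can thus write uniquely
\[
w=\sum_jc_je_j+h,\qquad h\in X_c,
\]
and $|c|+\|h\|_X$ is comparable to $\|w\|_X$. Set $d=c_a-2bc_b$. By (a), \eqref{regime}, $\Delta\le b^6$ and Taylor's formula,
\[
w=(\tilde\gamma-\gamma)e_\gamma+\log\frac{\tilde\lambda}\lambda\,e_\lambda+\frac{\tilde\xi-\xi}\lambda\,e_\xi+(\tilde b-b)(e_b+2be_a)+O_X(b^{12}).
\]
Therefore,
\begin{equation}\label{init}
\|w\|_X\lesssim b^6,\qquad\Delta\lesssim\|w\|_X+b^{12},\qquad\|h\|_X+|d|+|c_\beta|\lesssim b^{12}.
\end{equation}
At time $s_2$, by (d), $w=Q_{\tilde p}-Q_p+\tilde\eps-\eps$ with $\tilde\eps-\eps\in X_c$, and
\[
Q_{\tilde p}-Q_p=(\tilde b-b)e_b+(\tilde\beta-\beta)e_\beta+O_X(b^{11}|\tilde p-p|).
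\]
Thus
\begin{equation}\label{final}
|c_\gamma|+|c_\lambda|+|c_\xi|+|c_a|\lesssim b^{11}\|w\|_X\quad\text{at time }s_2 .
\end{equation}

\emph{Step 2. Equation of $w$.} We have
\[
\partial_sw=i\bigl(w''-w+f'(\bQ_b)w\bigr)+\cD w+F_0,
\]
where $F_0$ is the sum of $i(f(v+w)-f(v)-f'(\bQ_b)w)$ and of the contribution of $\widetilde\Psi$. We claim that
\begin{equation}\label{F0}
\|F_0\|_X\lesssim b^6\|w\|_X+b^2b_1^{12}W .
\end{equation}
For $\widetilde\Psi$, this follows from (c). Next, let $e=v-\bQ_b$ and $\tilde e=e+w$. Both are $O_X(b^6)$. In the expansion of $F_0$, the terms that contain a factor $\bQ_b$ are $O_X(b^6\|w\|_X)$ by \eqref{hardy}. It remains to estimate $f(\tilde e)-f(e)$. Let $g=|e|+|\tilde e|$ and $\eta=b_1^{12}\lambda/\lambda(s_1)$. By (b) and Lemma~\ref{le:decay}, $g\lesssim\langle y\rangle^{-\frac13}+\eta^{\frac13}$. Moreover,
\[
|(f(\tilde e)-f(e))'|\lesssim g^4|w'|+g^3|w||e'| .
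\]
For $\langle y\rangle\le\eta^{-1}$, we have $g^3\lesssim\langle y\rangle^{-1}$, so that $g^4\lesssim b^6$ and $g^3|w|\lesssim\|w\|_X$ by \eqref{hardy}. For $\langle y\rangle\geq\eta^{-1}$, we have $g^3|w|\le g^4\lesssim\eta^{\frac43}$. Hence $\|f(\tilde e)-f(e)\|_X\lesssim b^6\|w\|_X+b^6\eta^{\frac43}$, which proves \eqref{F0}.

Let $A_b=i(\partial_y^2-1+f'(\bQ_b))-b\Lambda$. We differentiate \eqref{eqQ} with respect to $p$ and along the symmetries. Up to errors $O_X(b^{12})$, this gives
\begin{align*}
A_be_\gamma&=0,&A_be_\lambda&=2be_\lambda-2e_\gamma,&A_be_\xi&=be_\xi,\\
A_be_a&=e_b,&A_be_b&=-e_\lambda-2be_b,&A_be_\beta&=2e_\xi-be_\beta .
\end{align*}
Set
\[
Y=\sup_{[s_1,s_2]}\frac{b^3\|w\|_X}W,\qquad Z=b_1^{12}+Y\sup_{s\geq s_1}b .
\]
By \eqref{F0}, $\|F_0\|_X+b^{12}|c|\lesssim b^2ZW$. We insert the decomposition of $w$ into its equation, use \eqref{regime}, and apply $\Pi$ as in the proof of Lemma~\ref{le:mod}. With a dot for $\frac d{ds}$, we obtain
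\begin{equation}\label{odec}
\begin{aligned}
&|\dot c_\gamma+2c_\lambda|+|\dot c_\lambda-2bc_\lambda+c_b|+|\dot c_\xi-bc_\xi-2c_\beta|\\
&\qquad+|\dot c_a|+|\dot d+2bd|+|\dot c_\beta+bc_\beta|\lesssim b\|h\|_\Loc+b^2ZW,
\end{aligned}
\end{equation}
and $h$ solves \eqref{eqh} with $\|F\|_X\lesssim b(\|h\|_\Loc+bZW)$.

\emph{Step 3. Forward integration.} We apply \eqref{en2} on successive intervals of length $b^{-1}$, starting from $s_1$. On such an interval, $\lambda$ is multiplied by $e^{-1}(1+o(1))$ and $W$ by $e^{-\alpha}(1+o(1))$. Since $\alpha<1$, the ratio $N_h/W$ is multiplied by a fixed factor less than $1$, up to an additive error $O(Z)$. By \eqref{init} at time $s_1$, we get $\|h\|_X\lesssim ZW$. The right-hand side of \eqref{odec} is then $O(bZW)$. Integrating the last two equations from $s_1$, and using $\alpha<1$ again, we obtain
\[
\|h\|_X+|d|+|c_\beta|\lesssim ZW .
\]

\emph{Step 4. Backward integration.} By \eqref{final}, the values of $c_\gamma,c_\lambda,c_\xi,c_a$ at $s_2$ are $O(ZW(s_2))$. We integrate the other equations in \eqref{odec} from $s_2$, using \eqref{integ} and $2bc_b=c_a-d$. We find successively
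\[
|c_a|\lesssim ZW,\quad|c_b|+|c_\xi|\lesssim b^{-1}ZW,\quad|c_\lambda|\lesssim b^{-2}ZW,\quad|c_\gamma|\lesssim b^{-3}ZW .
\]
Thus $Y\lesssim Z$. For $\bar s$ large, this means that $Y\lesssim b_1^{12}$, which is the bound on $w$. Finally, \eqref{init} gives $\Delta(s_1)\lesssim b_1^9$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{th1}}
Denote the parameters of $U$ by a superscript $U$. Fix $t_0^U$ such that \eqref{regime}, Lemma~\ref{le:decay} and $\lambda^U\le(b^U)^{12}$ hold for $U$ on $[t_0^U,T^U)$. The function $a^U$ is continuous, positive, and tends to $0$. For each large integer $n$, there is thus a time at which $a^U$ equals the value of $a$ at $s=n$. We choose a scaling of factor $\mu_n$, translations in time and space, and a phase rotation, such that the image $U_n$ of $U$ satisfies (d) at $s_2=n$. The inequality in (d) follows from \eqref{regime}. As long as the original time of $U$ is at least $t_0^U$, the solution $U_n$ satisfies (a), (b) with $\nu=\mu_n^{-1}$, and (c).

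Fix $\alpha\in(0,1)$ and $s_1\geq\bar s$ such that $2\sup_{s\geq s_1}b<b^U(t_0^U)$. Proposition~\ref{pr:comp} gives $\frac12b\le\tilde b\le2b$ on any subinterval $[s_1',n]$ of $[s_1,n]$ on which the original time of $U$ is at least $t_0^U$. Hence the time $t_0^U$ is never reached, and \eqref{comp} holds on $[s_1,n]$.

For fixed $s\geq s_1$, the bound $\tilde b\geq\frac12b(s)$ keeps the original time of $U$ in a compact subset of $[t_0^U,T^U)$. Since $\Delta(s_1)\le1$, the symmetries defining $U_n$ stay in a compact set. Along a subsequence, $U_n(t)$ converges in $H^1$, for each $t\in[t(s_1),T)$, to a solution $\widetilde U(t)$ of the required form. The sequence $(U_n)$ does not depend on $\alpha$. Passing to the limit in \eqref{comp} and using $b^{-1}\lesssim|\log\lambda|$, we see that the function $w$ associated with $\widetilde U$ satisfies, for $s$ large,
\begin{equation}\label{wfinal}
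\|w\|_X\lesssim\lambda^\alpha\quad\text{for every }\alpha<1,\qquad|v|+|v+w|\lesssim\langle y\rangle^{-\frac13}+\lambda^{\frac13}.
\end{equation}
In particular, $\widetilde U$ blows up at time $T$, and $\|\partial_x(u-\widetilde U)\|_{L^2}\lesssim\lambda^{\alpha-1}$. By \eqref{Tt}, this proves \eqref{th1b}.

By \eqref{wfinal}, \eqref{hardy} and $\|w\|_{H^1}\lesssim1$,
\begin{align*}
\|f(v+w)-f(v)\|_{L^2}&\lesssim\|\langle y\rangle^{-\frac43}w\|_{L^2}+\lambda^{\frac43}\lesssim\lambda^\alpha,\\
\|(f(v+w)-f(v))'\|_{L^2}&\lesssim\|w'\|_{L^2}+\|\langle y\rangle^{-1}w\|_{L^\infty}+\lambda\lesssim\lambda^\alpha .
\end{align*}
Given $\sigma<1$, choose $\alpha\in(\sigma,1)$. By scaling and \eqref{integ},
\[
\int^T\|f(\widetilde U)-f(u)\|_{H^\sigma}\,dt\lesssim\int^{+\infty}\lambda^{\alpha-\sigma}\,ds<+\infty .
\]
Duhamel's formula now gives \eqref{th1a}. The limit $h_*$ is the difference of the weak limits of $u$ and $\widetilde U$. The convergence is uniform in $x$, and $|(u-\widetilde U)(t,\xi(t))|\lesssim\lambda^{\alpha-\frac12}\to0$. Thus $h_*(x_0)=0$, and \eqref{th1c} is proved.\qed

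\subsection{The adiabatic law}
Let $s_2$ be large. In the rest of this section, $b$ without argument stands for $b(s_2)$, and $\lambda_2=\lambda(s_2)$. Define $s_1$ by $\lambda(s_1)=\lambda_2e^{30/b}$. By \eqref{regime} and \eqref{slowb}, $s_1\to+\infty$ as $s_2\to+\infty$, and $b(s)=b+O(b^{10})$ on $[s_1,s_2]$. Consider the self-similar function
\[
V(t,x)=\lambda_V^{-\frac12-\frac i{b'}}e^{i\gamma_V}V_{b'}\Bigl(\frac{x-x_V}{\lambda_V}\Bigr),\qquad\lambda_V=\sqrt{2b'(T_V-t)},
\]
where $b',T_V,x_V,\gamma_V$ are constants. It solves \eqref{nls} up to the rescaled error $\Psi_{b'}$. By Lemma~\ref{le:V} and \eqref{declip}, it satisfies (a), and (b) with $\nu=0$. Its parameter $\tilde a=b'^2+O(b'^{12})$ is continuous in $b'$. We can therefore choose $b'=b+O(b^{11})$, and then the three other constants, so that (d) holds. Condition (c) holds with $\alpha=\frac1{10}$, by Lemma~\ref{le:V}~(ii). Proposition~\ref{pr:comp} with $\tilde u=V$ gives, on $[s_1,s_2]$,
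\begin{equation}\label{wV}
\|w\|_X\le e^{-\frac3b}\Bigl(\frac\lambda{\lambda_2}\Bigr)^{\frac1{10}},\qquad\Bigl|\frac{\lambda_V}\lambda-1\Bigr|+\frac{|x_V-\xi|}\lambda\lesssim b^6 .
\end{equation}
Note that $|z_{b'}|^2\sim4\sqrt3\,b^{-1}e^{-\pi/b}$. Thus, at time $s_2$, $w$ is much smaller than the tail of $V_{b'}$.

Let $\chi_0$ be an even cut-off function, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Set
\[
\chi(s,y)=\chi_0(b(s)^2y),\qquad m(s)=\int\chi|v|^2-M(Q).
\]
By \eqref{MQ}, \eqref{regime} and \eqref{hardy}, $m(s)=m_0b(s)^2+O(b(s)^4)$. By \eqref{eqv},
\[
m_s=\int\partial_y\chi\,\Bigl(2\Im(\bar vv')+\Bigl(-\frac{\lambda_s}\lambda y-\frac{\xi_s}\lambda+2\frac{b_s}by\Bigr)|v|^2\Bigr).
\]
At time $s_2$, on the support of $\partial_y\chi$, \eqref{wV} and Lemma~\ref{le:V}~(iii) give $|v|^2=|z_{b'}|^2|y|^{-1}(1+O(b))$, and the $L^2$ norm of $v'$ there is $O(b|z_{b'}|)$. Hence
\[
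m_s(s_2)=-2b|z_{b'}|^2(1+O(b))=-(8\sqrt3+o(1))e^{-\pi/b}.
\]
The time $s_2$ is arbitrary. Therefore, $\mathfrak b=(m/m_0)^{\frac12}$ satisfies $\mathfrak b(s)=b(s)+O(b(s)^3)$ and
\begin{equation}\label{adiabatic}
\frac{d}{ds}\,\mathfrak b^2=-\Bigl(\frac{1024}{\pi^3}+o(1)\Bigr)e^{-\pi/\mathfrak b}.
\end{equation}
Consequently,
\[
\frac d{ds}\bigl(\mathfrak b^4e^{\pi/\mathfrak b}\bigr)\sim\frac{512}{\pi^2}\,\mathfrak b\sim\frac{512}{\pi^2}\frac d{ds}|\log\lambda| .
\]
By integration, as $s\to+\infty$,
\begin{equation}\label{blambda}
b(s)^4e^{\pi/b(s)}\sim\frac{512}{\pi^2}|\log\lambda(s)|,\qquad b(s)\sim\frac\pi{\log|\log\lambda(s)|}.
\end{equation}
By \eqref{Tt} and \eqref{regime}, the left-hand side of \eqref{th2b} is $\pi/b(s)+o(1)$, and $|\log\lambda|\sim\frac12|\log(T-t)|$. Taking the logarithm in \eqref{blambda}, we obtain \eqref{th2b}.

\subsection{End of the proof of Theorem \ref{th2}}
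We may assume that $x_0=0$. Given $R>0$ small, choose $s_2$ such that $\lambda_2=Re^{-4/b}$, and let $s_1$ and $V$ be as above. Define $s_3\in(s_1,s_2)$ by $\lambda(s_3)=b^3R$, and let $t_j=t(s_j)$. The exponent $C$ in $b^{-C}$ may change from line to line. We claim that
\begin{equation}\label{claim}
|u(t,x)-V(t_2,x)|\lesssim b^{-C}R^{-\frac12}e^{-\frac2b}\qquad\text{for }t\in[t_2,T),\ R\le|x|\le2R .
\end{equation}

\emph{Step 1. Mass near $|x|=R$.} Let $\Sigma=\{R/2\le|x|\le3R\}$. Let $\zeta$ be a cut-off function at scale $R$, equal to $1$ on $\Sigma$ and supported in $\{R/4\le|x|\le4R\}$. The local conservation of mass gives
\[
\Bigl|\frac d{dt}\|\zeta u\|_{L^2}\Bigr|\lesssim R^{-1}\|\partial_xu\|_{L^2(\operatorname{supp}\zeta)} .
\]
By \eqref{wV} and Lemma~\ref{le:V}~(iii), the quantities $\|\zeta u(t_3)\|_{L^2}$ and, on $[t_3,t_2]$, $\lambda\|\partial_xu\|_{L^2(\operatorname{supp}\zeta)}$ are $O(b^{-C}e^{-\frac\pi{2b}})$. After $t_2$, we use $\|\partial_xu\|_{L^2}\lesssim\lambda^{-1}$ and $\int_{t_2}^T\lambda^{-1}dt\lesssim b^{-1}\lambda_2$. Thus $\|u\|_{L^2(\Sigma)}^2\lesssim e^{-3/b}$ on $[t_3,T)$. By Lemma~\ref{le:decay},
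\begin{equation}\label{shell}
\int_\Sigma|f(u)|\lesssim\lambda^{-\frac12}R^{-1}e^{-\frac3b}\qquad\text{on }[t_3,T).
\end{equation}

\emph{Step 2. Duhamel's formula.} For $t\geq t_2$,
\begin{equation}\label{duh}
u(t)-e^{i(t-t_2)\partial_x^2}V(t_2)=e^{i(t-t_1)\partial_x^2}(u-V)(t_1)+i\int_{t_1}^te^{i(t-t')\partial_x^2}G(t')\,dt',
\end{equation}
where $G=f(u)+i\partial_tV+\partial_x^2V$ before $t_2$, and $G=f(u)$ after $t_2$. By Lemma~\ref{le:V}~(ii), $G=f(u)$ on $\Sigma$ after $t_3$.

Let us estimate $G$. By Lemma~\ref{le:V}~(i), on $[s_1,s_2]$ we have $|v+w|\lesssim\langle y\rangle^{-\frac12}$ and $\|(v+w)'\|_{L^1}\lesssim1$. In particular, $w$ is bounded in $L^{8/3}$, and so $\|w\|_{L^\infty}\lesssim\|w'\|_{L^2}^{3/7}$. Expanding $f(v)$ around $v+w$ and using \eqref{hardy}, we get $\|f(v+w)-f(v)\|_{W^{1,1}}\lesssim\|w\|_X$. Hence
\begin{equation}\label{G}
\lambda^{\frac32}\|G\|_{L^1}+\lambda^{\frac52}\|\partial_xG\|_{L^1}\lesssim
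\begin{cases}e^{-\frac{2.6}b}(\lambda/R)^{\frac1{10}}&\text{on }[t_1,t_2],\\1&\text{on }(t_2,T).\end{cases}
\end{equation}

We now bound the terms of \eqref{duh} at a point $x$ with $R\le|x|\le2R$. Write $\tau=t-t'$.
\begin{itemize}
\item The first term on the right is $O(\lambda(s_1)^{-\frac12})=O(R^{-\frac12}e^{-13/b})$. For $u$, this is the Gagliardo--Nirenberg inequality. For $V$, it is \eqref{K} with radius $(t-t_1)^{\frac12}$.
\item For $t'\le t_3$, we have $\tau\gtrsim\lambda(t')^2$. The bound $\tau^{-\frac12}\|G\|_{L^1}$ and \eqref{G} give a contribution $O(b^{-C}R^{-\frac12}e^{-2.6/b})$.
\item For $t'\geq t_3$, we use \eqref{K} with radius $R/2$, and $\tau\le T-t'$. By \eqref{G}, \eqref{Tt} and \eqref{integ}, the term in $\partial_xG$ contributes at most
\[
b^{-C}\bigl(R^{-\frac12}e^{-\frac{2.6}b}+R^{-1}\lambda_2^{\frac12}\bigr)\lesssim b^{-C}R^{-\frac12}e^{-\frac2b}.
\]
Since $\lambda$ is decreasing, \eqref{shell} shows that the local term contributes at most
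\[
R^{-1}e^{-\frac3b}\int_{t_3}^T(T-t')^{-\frac12}\lambda^{-\frac12}\,dt'\lesssim b^{-C}R^{-\frac12}e^{-\frac3b}.
\]
\item On the left, $t-t_2\lesssim b^{-1}\lambda_2^2$. We apply \eqref{K} with radius $R/2$ to $(1-\zeta)V(t_2)$, and the bound $\|(e^{i\tau\partial_x^2}-1)g\|_{L^\infty}\lesssim\tau^{\frac14}\|g'\|_{L^2}$ to $g=\zeta V(t_2)$. This shows that $e^{i(t-t_2)\partial_x^2}V(t_2)$ differs from $V(t_2)$ at $x$ by $O(b^{-C}R^{-1}\lambda_2^{\frac12})$.
\end{itemize}
This proves \eqref{claim}.

\emph{Step 3. Conclusion.} Since $u(t)\rightharpoonup r_*$, the bound \eqref{claim} holds almost everywhere with $r_*$ in place of $u(t)$. We have $|x_V|\lesssim\lambda_2$ and $2>\frac\pi2$. By Lemma~\ref{le:V}~(iii), it follows that
\begin{equation}\label{shellprofile}
r_*(x)=e^{i\gamma_V}z_{b'}|x|^{-\frac12-\frac i{b'}}(1+o(1))\qquad\text{for a.e. }R\le|x|\le2R,
\end{equation}
uniformly as $R\to0$. By \eqref{blambda}, $|\log\lambda_2|\sim|\log R|$ and
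\[
b'\sim\frac\pi{\log|\log R|},\qquad
|z_{b'}|^2\sim\frac{4\sqrt3\,\pi^2b^3}{512\,|\log R|}\sim\frac{\sqrt3\,\pi^5}{128\,|\log R|\,(\log|\log R|)^3}.
\]
Take $R=(2/3)^k$, $k$ large. The phases in \eqref{shellprofile} are affine functions of $\log|x|$ with slope $-1/b'$. On the overlap of two consecutive shells, they agree up to $o(1)$ after adding suitable multiples of $2\pi$. Gluing them with a partition of unity in $\log|x|$, we obtain the function $\Phi$ and \eqref{th2a}.\qed

\appendix
\section{}\label{app}

We prove Lemma~\ref{le:V}, working on $y\geq0$. Let $q=1-\frac14b^2y^2$ and $S(y)=\int_0^y\sqrt{q_+}$. Then $S(2/b)=\frac\pi{2b}$, and $bS(1/b)\approx0.957$, $bS(3/(2b))\approx1.344$. If $V=e^{-iby^2/4}P$, then
\[
V''-V+ib\Lambda V+f(V)=e^{-iby^2/4}\bigl(P''-qP+f(P)\bigr).
\]

\subsection*{The outgoing linear solution}
Let $D_\nu$ be the parabolic cylinder function of index $\nu=-\frac12-\frac ib$, and
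\[
\phi(y)=D_\nu(e^{-i\frac\pi4}\sqrt b\,y)/D_\nu(0).
\]
Then $\phi''=q\phi$ and, by \cite[\S\S12.2, 12.9]{NIST}, $\phi$ is asymptotic to a multiple of $y^\nu e^{iby^2/4}$, and
\[
\phi'(0)=-\sqrt{2b}\,e^{-i\frac\pi4}\,\frac{\Gamma(\frac34+\frac i{2b})}{\Gamma(\frac14+\frac i{2b})}.
\]
By Stirling's formula, $|\phi'(0)|\to1$ as $b\to0$. By the reflection formula, the argument of the quotient is $\frac\pi4-\arctan e^{-\pi/b}$. Therefore, the constant $j=\Im(\bar\phi\phi')$ satisfies $j\sim e^{-\pi/b}$.

For $y\geq3/b$, let $k=\sqrt{-q}=\frac{by}2-\frac1{by}+O(b^{-3}y^{-3})$. The Liouville--Green approximation \cite[Chapter~6]{Ol} gives, for some constant of integration,
\[
\phi=j^{\frac12}k^{-\frac12}e^{i\int k}\bigl(1+O(b^{-1}y^{-2})\bigr),\qquad\phi'=ik\phi\bigl(1+O(b^{-1}y^{-2})\bigr).
\]
Thus $\psi=e^{-iby^2/4}\phi$ satisfies $|\psi|\lesssim(j/by)^{\frac12}$ and $|\psi'|\lesssim|\psi|/(by)$ for $y\geq3/b$, and
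\begin{equation}\label{psi}
\psi=z\,y^{-\frac12-\frac ib}\bigl(1+O(b^{-3}y^{-2})\bigr)\quad\text{for }y\geq b^{-2},\qquad|z|^2=2j/b .
\end{equation}
The quantity $H=|\phi'|^2+(|q|+b^2)|\phi|^2$ satisfies
\[
|H'|\le\Bigl(2\sqrt{q_+}+b+\frac{|q'|}{|q|+b^2}\Bigr)H .
\]
Integrating backward from $3/b$, we get
\begin{equation}\label{phibound}
|\phi|+|\phi'|\lesssim b^{-C}e^{-S}\qquad\text{on }[0,3/b].
\end{equation}
On $[0,3/(2b)]$, there is a basis of real solutions $q^{-\frac14}e^{\pm S}(1+O(b))$, whose derivatives have the corresponding expansions. By \eqref{phibound} at the right endpoint, the coefficient of the growing solution in $\phi$ is $O(b^{-C}e^{-2S(3/(2b))})$. Write $\phi=\phi_1+i\phi_2$. Since $\phi(0)=1$ and $\phi_2'(0)=j$, we deduce that on $[0,1/b]$,
\begin{equation}\label{phi12}
\phi_1=q^{-\frac14}e^{-S}(1+O(b)),\qquad|\phi_1'|\lesssim\phi_1,\qquad|\phi_2|+|\phi_2'|\lesssim je^S .
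\end{equation}

\subsection*{The nonlinear profile}
Note that $Q\sim K_0e^{-y}$ with $K_0^2=2\sqrt3$. Let $\chi_1$ be a smooth function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$, and let $\theta(y)=\chi_1(b^{-1}+1-y)$. For $K$ close to $K_0$, let $P$ be the real solution of
\[
P''-qP+\theta P^5=0,\qquad P=K\phi_1\ \text{ for }y\geq1/b .
\]
Writing $P=K\phi_1g$, we have
\[
g(y)=1-K^4\int_y^{1/b}\Bigl(\int_y^{y'}\frac{\phi_1(y')^2}{\phi_1(y'')^2}\,dy''\Bigr)(\theta\phi_1^4g^5)(y')\,dy' .
\]
By \eqref{phi12}, the inner integral is bounded and $\phi_1^4\lesssim e^{-3y}$. This equation is thus solved by contraction on $[y_*,1/b]$, with $y_*$ large and independent of $b$. As $b\to0$, its solution converges, together with its derivative in $K$. By continuous dependence on $[0,y_*]$, $P$ converges locally in $\mathcal C^1$ to $Q(y-\log(K/K_0))$, again together with its derivative in $K$. Since $Q''(0)\neq0$, there is a unique $K_b$ near $K_0$ for which $P'(0)=0$. It is continuous in $b$ and tends to $K_0$. We fix this value. Then $|P|+|P'|\lesssim e^{-S}$ on $[0,1/b]$, and $P\to Q$ uniformly there. We define the even function $V_b$ by
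\[
V_b=e^{-iby^2/4}(P+iK_b\chi_1\phi_2)\qquad\text{for }y\geq0 .
\]

For $y\geq1/b$, $V_b=K_b\psi$. This gives $\Psi_b=f(V_b)$ there. By \eqref{psi}, it also gives (iii), with $|z_b|^2=2K_b^2j/b$. In general,
\[
e^{iby^2/4}\Psi_b=f(P+iK_b\chi_1\phi_2)-\theta P^5+iK_b(\chi_1''\phi_2+2\chi_1'\phi_2').
\]
On $[0,b^{-1}-1]$, this function and its derivative are $O(j)$ by \eqref{phi12}. Beyond this interval, $\Psi_b$ is quintic in quantities of size $O(b^{-C}e^{-S(1/b)})$, and it decays like $y^{-\frac52}$. Since $\pi>3.1$ and $5bS(1/b)>4$, (ii) follows.

The last two bounds in (i) follow from the above estimates. For the first one, consider the even function $r=(P-P_{b^2})\chi_0(b^{\frac12}y)$. By \eqref{eqP} and the exponential decay of $P$ and $P_{b^2}$,
\[
\|L_+r\|_{L^2}\le o(1)\|r\|_{L^2}+O(b^{14}).
\]
As $L_+$ is invertible on even functions, $\|r\|_{H^2}\lesssim b^{14}$. The remaining part of $V_b-\bQ_b$ is smaller in $X$ than any power of $b$. This completes the proof.\qed

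\end{document}
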